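\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\adj}{\mathop{\rm adj}}

\begin{document}

\title{Entire solutions of Bellman and Isaacs equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We classify the entire solutions of uniformly elliptic equations $F(D^2u)=0$ in the plane, with no smoothness assumption on $F$. Taking the Hessian as the independent variable, we put these solutions in bijection with entire holomorphic functions, and we read off their growth rates from a periodic linear differential equation. We then solve the open problem of classifying the solutions of subcubic growth for convex $F$. Either all of them are quadratic polynomials, or the others form, up to affine functions, one four-parameter family with a single growth exponent $2+\sigma$. If $F$ is also homogeneous, it has at most one homogeneous solution of degree in $(2,3)$, up to dilation and change of $x$ into $-x$. As an application, $C^{2,1}$ regularity fails for every Bellman equation with three linearly independent constant-coefficient operators.

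\bigskip

\noindent\textbf{Keywords.} Bellman equation, Isaacs equation, entire solution, Liouville theorem, hodograph transformation, Beltrami equation, Floquet theory, optimal regularity

\section{Introduction}

Bellman equations describe the value functions of controlled diffusions (see Krylov \cite{K1}), and Isaacs equations those of zero-sum stochastic differential games (see Fleming, Souganidis \cite{FS}). Their operators are Lipschitz but usually not differentiable, so Schauder theory does not give the regularity of their solutions. For uniformly elliptic equations in the plane, Nirenberg \cite{N} proved a $C^{2,\alpha}$ estimate with some small $\alpha>0$. Evans \cite{E} and Krylov \cite{K2} did so for convex equations in every dimension.

Much less is known about the best exponent. Br\'ezis, Evans \cite{BE} asked whether every $\alpha<1$ is admissible for the maximum of two linear operators. For two constant-coefficient operators in the plane, Caffarelli, De Silva and Savin \cite{CDS} obtained a $C^{2,1}$ estimate. Recently, Fern\'andez-Real \cite{FR} found homogeneous solutions of degree less than three, for two operators in $\R^4$ and for one particular triple of operators in $\R^2$. The planar example has degree $2+\arctan2/\arctan3$.

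Blow-up arguments reduce the question of optimal regularity to the study of entire solutions that grow more slowly than $|x|^3$. As pointed out in \cite[Section 1.1]{FR}, with reference to Colombo, Fern\'andez-Real and Ros-Oton \cite[Section 1.3]{CFR}, the possible homogeneities and the classification of such solutions are open even for convex Lipschitz operators in the plane. This is the problem solved here.

More precisely, we study
\begin{equation}\label{eq}
F(D^2u)=0\quad\mbox{in }\R^2,
\end{equation}
where $F$ is uniformly elliptic. We show that the solutions of (\ref{eq}), modulo affine functions, correspond bijectively to entire holomorphic functions, and those of polynomial growth to polynomials (Theorem \ref{th3.1}). If $F$ is homogeneous, we attach to it numbers $0<\beta_d^-\le\beta_d^+$, $d\ge1$, which are periodic eigenvalues of an explicit $2\times2$ system. The homogeneities larger than two are exactly the numbers $2+1/\beta_d^\pm$ (Theorem \ref{th4.1}). For an operator that is homogeneous only asymptotically, they are still the growth exponents (Theorem \ref{th4.2}). These results cover Isaacs equations as well.

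The main step concerns convex operators. We prove that $\beta_1^+$ is then the only one of these numbers that can exceed $1$. This gives the classification of subcubic solutions in terms of the single number $\sigma(F)=1/\beta_1^+$ (Theorem \ref{th5.1}). It follows that the phenomenon found in \cite{FR} occurs for every linearly independent triple of operators (Theorem \ref{th6.1}). It never occurs under a rotational symmetry of order other than three (Proposition \ref{pro6.1}). Finally, $\min\{\sigma(F),1\}$ is the supremum of the admissible H\"older exponents of $D^2u$ (Theorem \ref{th6.2}).

Several of our tools are classical. The quasiregularity of second derivatives goes back to \cite{N}; for autonomous Beltrami equations it is exploited by Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK}. For hodograph transformations and linear families of quasiconformal maps we refer to Astala, Iwaniec and Martin \cite{AIM} and to Bojarski, D'Onofrio, Iwaniec and Sbordone \cite{BDIS}. Our description of periodic eigenvalues is the usual oscillation theory, as in Magnus, Winkler \cite{MW}. The spectral inequality for convex operators rests on a separate positivity identity, formula (\ref{key}).

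Section 2 collects the facts on planar equations and quasiconformal maps that we need. Section 3 contains the representation theorem, and Section 4 determines the homogeneities and growth rates. The classification theorem is proved in Section 5 and applied in Section 6. The Appendix proves a known lemma on linear Beltrami equations.

\section{Preliminaries}

We identify $x\in\R^2$ with $z=x_1+ix_2$. We write $\mathcal S$ for the space of real symmetric $2\times2$ matrices, $J$ for the rotation by $\pi/2$, and $e_\theta=(\cos\theta,\sin\theta)$.

\subsection{Fully nonlinear equations in the plane}

The operator $F:\mathcal S\to\R$ is always assumed to satisfy:
\begin{description}
\item[$(\mathbf{H2.1})$] There are $0<\lambda\le\Lambda$ such that $\lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N$ for all $M,N\in\mathcal S$ with $N\ge0$.
\end{description}
The following conditions are imposed only where stated.
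\begin{description}
\item[$(\mathbf{H2.2})$] $F$ is convex.
\item[$(\mathbf{H2.3})$] $F(tM)=tF(M)$ for all $t>0$, $M\in\mathcal S$.
\item[$(\mathbf{H2.4})$] The limit $F_\infty(M):=\lim_{R\to\infty}F(RM)/R$ exists for all $M\in\mathcal S$.
\end{description}

\begin{remark}
Each of $(\mathbf{H2.2})$ and $(\mathbf{H2.3})$ implies $(\mathbf{H2.4})$. The operator $F_\infty$ satisfies $(\mathbf{H2.1})$ and $(\mathbf{H2.3})$, and it is convex if $F$ is.
\end{remark}

\begin{definition}
An entire solution is a continuous viscosity solution of (\ref{eq}). It has polynomial growth if $|u(x)|\le C(1+|x|)^\gamma$ for some $C$ and $\gamma$. It is subcubic if this holds with some $\gamma<3$.
\end{definition}

We use Nirenberg's theorem in the following form (see \cite{N} and \cite[Chapter 4]{FRRO}).

\begin{lemma}\label{le2.1}
There are $\alpha_0,C>0$, depending only on $\lambda,\Lambda$, such that every viscosity solution of $F(D^2u)=0$ in $B_1\subset\R^2$ is of class $C^2$ and satisfies
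\[
\|u\|_{C^{2,\alpha_0}(B_{1/2})}\le C(\|u\|_{L^\infty(B_1)}+|F(0)|).
\]
\end{lemma}

For $\zeta\in\C$ and $\tau\in\R$ we put
\[
\M(\zeta,\tau):=2\begin{pmatrix}\tau+\mathrm{Re}\,\zeta&-\mathrm{Im}\,\zeta\\-\mathrm{Im}\,\zeta&\tau-\mathrm{Re}\,\zeta\end{pmatrix}.
\]
This matrix has eigenvalues $2(\tau\pm|\zeta|)$, and $D^2u=\M(u_{zz},u_{z\bar z})$. By $(\mathbf{H2.1})$, the algebraic equation $F(\M(\zeta,\tau))=0$ has a unique root $\tau=h(\zeta)$. If two distinct matrices are zeros of $F$, their difference has eigenvalues of opposite signs, whose moduli have ratio at most $\Lambda/\lambda$. Hence
\[
|h(\zeta)-h(\zeta')|\le k|\zeta-\zeta'|,\qquad k:=\frac{\Lambda-\lambda}{\Lambda+\lambda}<1,
\]
and (\ref{eq}) is equivalent to $u_{z\bar z}=h(u_{zz})$. Conversely, every real function $h$ with Lipschitz constant less than $1$ comes from the operator $\tau-h(\zeta)$.

The function $h$ is concave under $(\mathbf{H2.2})$ and homogeneous under $(\mathbf{H2.3})$. Under $(\mathbf{H2.4})$, $h(R\,\cdot)/R$ converges locally uniformly to the function $h_\infty$ associated with $F_\infty$. We set $\kappa:=k/(2-k)<1$.

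\subsection{Quasiconformal maps and linear Beltrami equations}

A continuous map $f\in W^{1,2}_{loc}(\C;\C)$ is $\kappa$-quasiregular if $|f_{\bar z}|\le\kappa|f_z|$ a.e. It is $\kappa$-quasiconformal if it is also a homeomorphism. The following facts can be found in \cite[Chapters 3 and 5]{AIM}.
\begin{description}
\item[(Q1)] A nonconstant $\kappa$-quasiregular map of $\C$ has the form $\Phi\circ\varphi$, with $\Phi$ entire and $\varphi:\C\to\C$ $\kappa$-quasiconformal.
\item[(Q2)] A quasiconformal map has a quasiconformal inverse, preserves null sets and has positive Jacobian a.e. Composition with it preserves the class of continuous $W^{1,2}_{loc}$ functions, and the chain rule holds a.e.
\item[(Q3)] If $\psi$ is $\kappa$-quasiconformal and $\psi(0)=0$, then $|\psi(w)|\le C_\kappa|\psi(w')|$ whenever $|w|\le2|w'|$. In particular, $\psi$ has polynomial growth.
\item[(Q4)] A sequence of $\kappa$-quasiconformal maps with $\psi_n(0)=0$ and $\psi_n(1)$ bounded has a subsequence that converges locally uniformly and weakly in $W^{1,2}_{loc}$. The limit is $\kappa$-quasiconformal or zero.
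\end{description}

\begin{lemma}\label{le2.2}
Let $\mu,\nu$ be measurable on $\C$, with $|\mu|+|\nu|\le\kappa<1$. Let $\V$ consist of $0$ and of all quasiconformal solutions of
\begin{equation}\label{belt}
\psi_{\bar w}=\mu\psi_w+\nu\overline{\psi_w},\qquad\psi(0)=0.
\end{equation}
Then $\V$ is a real vector space, and for each $w_0\ne0$ the map $\psi\mapsto\psi(w_0)$ is a real-linear isomorphism of $\V$ onto $\C$.
\end{lemma}

This is known, see \cite{BDIS} and \cite[Chapter 6]{AIM}. A short proof is included in the Appendix.

\section{A representation theorem for entire solutions}

We first write (\ref{eq}) as a first order system for the Hessian.

\begin{lemma}\label{le3.1}
If $u$ is an entire solution, then $\zeta:=u_{zz}$ is $\kappa$-quasiregular and
\begin{equation}\label{closed}
d\zeta\wedge dz+d(h\circ\zeta)\wedge d\bar z=0\quad\mbox{a.e.}
\end{equation}
Conversely, every continuous $\zeta\in W^{1,2}_{loc}$ satisfying (\ref{closed}) equals $u_{zz}$ for an entire solution $u$, which is unique up to an affine function.
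\end{lemma}

\begin{proof}
The map $f=u_z$ is $C^1$ and $f_{\bar z}=h(f_z)$. Its difference quotients are therefore $k$-quasiregular, and they are locally uniformly bounded. Caccioppoli's inequality bounds them in $W^{1,2}_{loc}$, so $\zeta\in W^{1,2}_{loc}$. The form $df=\zeta\,dz+h(\zeta)\,d\bar z$ is closed, which is (\ref{closed}), that is, $\zeta_{\bar z}=(h\circ\zeta)_z$. Thus $|\zeta_{\bar z}|\le\frac k2(|\zeta_z|+|\zeta_{\bar z}|)$, and $|\zeta_{\bar z}|\le\kappa|\zeta_z|$.

Conversely, (\ref{closed}) gives $f\in C^1$ with $f_z=\zeta$ and $f_{\bar z}=h(\zeta)$. Since $f_{\bar z}$ is real, the real form $f\,dz+\bar f\,d\bar z$ is closed. Any primitive $u$ is the required solution.
\end{proof}

The system (\ref{closed}) is linear in $z$. To use this, we fix a nonconstant entire function $\Phi$ and consider the equation
\begin{equation}\label{lin}
d\Phi\wedge d\psi+d(h\circ\Phi)\wedge d\bar\psi=0\quad\mbox{a.e.}
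\end{equation}
for an unknown $\psi=\psi(w)$. With $\eta=h\circ\Phi$, it reads
\[
\psi_{\bar w}=a\,\overline{\psi_w}+b\,\overline{\psi_{\bar w}},\qquad a=-\eta_w/\Phi',\quad b=\eta_{\bar w}/\Phi',\quad|a|,|b|\le k/2 .
\]
Solving for $\psi_{\bar w}$ gives an equation of the form (\ref{belt}), with $|\mu|+|\nu|=|a|/(1-|b|)\le\kappa$. We denote by $\V(h,\Phi)$ the two-dimensional space provided by Lemma \ref{le2.2}.

\begin{theorem}\label{th3.1}
Assume $(\mathbf{H2.1})$.

{\rm(i)} Let $\Phi$ be a nonconstant entire function, $z_0\in\C$ and $\psi\in\V(h,\Phi)\setminus\{0\}$. There is an entire solution $u$, unique up to an affine function, such that
\begin{equation}\label{rep}
D^2u(z_0+\psi(w))=\M\big(\Phi(w),h(\Phi(w))\big),\quad w\in\C.
\end{equation}
Every entire solution that is not a quadratic polynomial is of this form.

{\rm(ii)} Normalize $z_0=0$ and $\psi(1)=1$, and put $\Phi\equiv u_{zz}$ if $u$ is quadratic. Then $u\mapsto\Phi$ is a bijection from the entire solutions, modulo affine functions, onto the entire functions.

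{\rm(iii)} The solution $u$ has polynomial growth if and only if $\Phi$ is a polynomial.
\end{theorem}

\begin{proof}
Let $\psi$ be quasiconformal and $\zeta(z_0+\psi(w))=\Phi(w)$. By (Q2), equation (\ref{lin}) is the pull-back of (\ref{closed}), and the two are equivalent. Lemma \ref{le3.1} then gives the first claim of (i). If $u$ is not quadratic, $\zeta=u_{zz}$ is nonconstant. By (Q1) we can write $\zeta=\Phi\circ\varphi$ with $\varphi(0)=0$ and $\varphi(1)=1$, and we take $\psi=\varphi^{-1}$. This gives the second claim.

For (ii), suppose that $\Phi_1\circ\varphi_1=\Phi_2\circ\varphi_2$ are two normalized factorizations. The homeomorphism $\varphi_2\circ\varphi_1^{-1}$ is holomorphic off a discrete set. So it is affine, and hence the identity. Thus $u$ determines $\Phi$. Conversely, $\Phi$ determines the normalized $\psi$ by Lemma \ref{le2.2}.

By Lemma \ref{le2.1} and scaling, $u$ has polynomial growth if and only if $\zeta$ has. By (Q3), applied to $\psi$ and $\psi^{-1}$, this holds if and only if $\Phi$ has polynomial growth. This proves (iii).
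\end{proof}

\begin{remark}\label{re3.1}
An affine change of $w$ preserves the form (\ref{rep}). So if $\Phi$ is a polynomial, we may take it monic. We call its degree $d$ the degree of the Hessian of $u$. The case $d=1$ means that $D^2u$ is a homeomorphism of $\R^2$ onto $\{F=0\}$. We can then take $\Phi(w)=w$, and $u$ determines the pair $(z_0,\psi)$. We write $\V_F:=\V(h,w)$.
\end{remark}

The spaces $\V(h,\Phi)$ depend continuously on the data.

\begin{lemma}\label{le3.2}
Let $h_n\to h$ and $\Phi_n\to\Phi$ locally uniformly, where the $h_n$ are $k$-Lipschitz and $\Phi_n,\Phi$ are nonconstant entire functions. If $\psi_n\in\V(h_n,\Phi_n)$ and $\psi_n(1)=c$ for all $n$, then $\psi_n$ converges locally uniformly to the element of $\V(h,\Phi)$ with value $c$ at $1$.
\end{lemma}

\begin{proof}
Equation (\ref{lin}) says that $\Phi\,d\psi+(h\circ\Phi)\,d\bar\psi$ is closed in the sense of distributions. This property passes to the limits given by (Q4). Lemma \ref{le2.2} identifies every such limit.
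\end{proof}

\section{Homogeneous solutions and growth at infinity}

In the first part of this section we assume $(\mathbf{H2.3})$. Put
\begin{equation}\label{curve}
g(s):=h(e^{is}),\qquad M(s):=\frac{\M(e^{is},g(s))}{2\sqrt{1-g(s)^2}},\qquad K(s):=M(s)^{-1}M'(s).
\end{equation}
Then $M$ is Lipschitz and $2\pi$-periodic, $\det M=-1$, and the nonzero zeros of $F$ are the matrices $e^tM(s)$.

Since $\det M$ is constant, $\tr K=0$, so $W:=-JK$ is symmetric. Writing $M(s)=\M(\zeta(s),\tau(s))$, we have $|\tau'|\le k|\zeta'|$ and $|\zeta'|\ge1/2$. Hence
\[
\det W=-\det M'=4(|\zeta'|^2-\tau'^2)\ge1-k^2 .
\]
For $g=0$ we have $W=I$. Replacing $g$ by $\vartheta g$, $0\le\vartheta\le1$, we see by continuity that $W$ is positive definite. It is bounded, and therefore uniformly positive definite.

For $\beta>0$ consider the periodic system
\begin{equation}\label{ode}
X'(s)=\beta K(s)X(s),\qquad X(s)\in\R^2 .
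\end{equation}
If $X=re_\theta$ is a nonzero solution, then $\theta'=\beta\langle We_\theta,e_\theta\rangle>0$. We denote by $\Theta_d(\beta,\theta_0)$ the increment of $\theta$ on $[0,2\pi d]$ when $\theta(0)=\theta_0$. It is continuous and $\pi$-periodic in $\theta_0$. As a function of $\beta$ it increases strictly from $0$ to $\infty$.

\begin{definition}\label{def4.1}
For $d\ge1$, the numbers $0<\beta_d^-\le\beta_d^+$ are defined by
\[
\max_{\theta_0}\Theta_d(\beta_d^-,\theta_0)=2\pi,\qquad\min_{\theta_0}\Theta_d(\beta_d^+,\theta_0)=2\pi .
\]
A $d$-loop is a nonzero $2\pi d$-periodic solution of (\ref{ode}) whose argument increases by $2\pi$ in one period.
\end{definition}

\begin{lemma}\label{le4.1}
A $d$-loop exists if and only if $\beta\in\{\beta_d^-,\beta_d^+\}$. If $\beta_d^-<\beta_d^+$, each of these two values has exactly one $d$-loop, up to a real factor. If $\beta_d^-=\beta_d^+$, every nonzero solution for this value is a $d$-loop.
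\end{lemma}

\begin{proof}
Let $T$ be the transfer matrix of (\ref{ode}) over $[0,2\pi d]$. Since $\det T=1$,
\begin{equation}\label{der}
\partial_{\theta_0}\Theta_d(\beta,\theta_0)=|Te_{\theta_0}|^{-2}-1 .
\end{equation}
If $\beta=\beta_d^\pm$, then $\Theta_d=2\pi$ at an extremum $\theta_0$, and (\ref{der}) gives $Te_{\theta_0}=e_{\theta_0}$. So a $d$-loop exists.

Conversely, suppose that a $d$-loop starts at $e_{\theta_0}$. Then $T$ is the identity or a shear. In the first case $\Theta_d\equiv2\pi$, so $\beta=\beta_d^-=\beta_d^+$. In the second case $\Theta_d-2\pi$ vanishes exactly on $\theta_0+\pi\Z$, and so has one sign elsewhere. Then $\beta$ equals exactly one of $\beta_d^\pm$.
\end{proof}

\begin{remark}\label{re4.1}
Suppose that $g_n\to g$ in $W^{1,1}(\R/2\pi\Z)$ and that the functions $h_n$ have a common Lipschitz constant less than $1$. Then $K_n\to K$ in $L^1$, and $\Theta_d$ converges locally uniformly. By strict monotonicity in $\beta$, the numbers $\beta_d^\pm$ converge as well.
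\end{remark}

We choose $d$-loops $X_\pm$ for $\beta_d^\pm$, linearly independent if the two values coincide. On $\C\setminus\{0\}$ we use the coordinates
\[
s=d\arg w\in\R/2\pi d\Z,\qquad e^t=2\sqrt{1-g(s)^2}\,|w|^d ,
\]
in which $\M(w^d,h(w^d))=e^tM(s)$.

\begin{theorem}\label{th4.1}
Assume $(\mathbf{H2.1})$ and $(\mathbf{H2.3})$.

{\rm(i)} The maps $\psi_\pm=e^{\beta_d^\pm t}X_\pm(s)$ form a basis of $\V(h,w^d)$.

{\rm(ii)} Let $\sigma>0$. A nonzero entire solution that is homogeneous of degree $2+\sigma$ exists if and only if $1/\sigma\in\{\beta_d^\pm:d\ge1\}$. These solutions are exactly those given by $u(0)=0$, $Du(0)=0$ and
\[
D^2u\big(e^{t/\sigma}X(s)\big)=e^tM(s),
\]
where $d\ge1$ and $X$ is a $d$-loop for $\beta=1/\sigma$.
\end{theorem}

\begin{proof}
(i) In real notation, (\ref{lin}) is the system $\sum_jdH_{ij}\wedge d\psi_j=0$, $i=1,2$, where $H=e^tM(s)$. This means $M\partial_s\psi=M'\partial_t\psi$, which $\psi_\pm$ satisfy by (\ref{ode}). The argument of $X_\pm$ increases strictly and makes one turn. So $\psi_\pm$, extended by $\psi_\pm(0)=0$, are homeomorphisms of the plane. They are locally Lipschitz away from $0$. The coordinates $(t,s)$ are bi-Lipschitz functions of $\log w$, and $\beta_d^\pm>0$, so the Dirichlet integrals of $\psi_\pm$ near $0$ are finite. Thus $\psi_\pm$ are linearly independent elements of $\V(h,w^d)$.

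(ii) By (i) and Theorem \ref{th3.1}, each $d$-loop gives a solution whose Hessian is homogeneous of degree $\sigma$. Conversely, let $u\ne0$ be homogeneous of degree $2+\sigma$. Then $\Phi$ in (\ref{rep}) is a nonconstant polynomial. The zero set of $u_{zz}$ is finite and invariant under dilations, so it is $\{0\}$. Hence we may take $\Phi=w^d$ and $z_0=0$.

For $\rho>0$ we have $\psi^{-1}(\rho z)^d=\rho^\sigma\psi^{-1}(z)^d$. By continuity in $\rho$, $\psi^{-1}(\rho z)=\rho^{\sigma/d}\psi^{-1}(z)$, that is, $\psi=e^{t/\sigma}X(s)$. By (i), $X$ is a $d$-loop for $\beta=1/\sigma$.
\end{proof}

We now drop the homogeneity. Under $(\mathbf{H2.4})$, the symbols $\beta_d^\pm$ always refer to $F_\infty$.

\begin{theorem}\label{th4.2}
Assume $(\mathbf{H2.1})$ and $(\mathbf{H2.4})$, and let $\Phi$ be a monic polynomial of degree $d\ge1$. There is a line $\mathcal L\subset\V(h,\Phi)$ through $0$ such that the solution $u$ in (\ref{rep}) satisfies
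\[
\lim_{R\to\infty}\frac{\log\sup_{B_R}|u|}{\log R}=
\begin{cases}2+1/\beta_d^-,&\psi\in\mathcal L\setminus\{0\},\\ 2+1/\beta_d^+,&\psi\notin\mathcal L.\end{cases}
\]
\end{theorem}

\begin{proof}
(1) For $\psi\in\V(h,\Phi)$ put $v_n:=\psi(2^n)$. By Lemma \ref{le2.2}, $v_{n+1}=G_nv_n$, with invertible real matrices $G_n$ that do not depend on $\psi$. For $R=2^n$,
\[
\psi(R\,\cdot)\in\V\big(R^{-d}h(R^d\,\cdot),\,R^{-d}\Phi(R\,\cdot)\big).
\]
By Lemma \ref{le3.2}, $G_n$ converges to the map $\chi(1)\mapsto\chi(2)$, $\chi\in\V(h_\infty,w^d)$. By Theorem \ref{th4.1}, this map is diagonalizable, with eigenvalues $\lambda_\pm=2^{d\beta_d^\pm}$.

(2) We claim that $|v_n|^{1/n}\to\lambda_-$ for the nonzero $\psi$ of some line $\mathcal L$, and that $|v_n|^{1/n}\to\lambda_+$ for $\psi\notin\mathcal L$. If $\lambda_-=\lambda_+$, this holds for any line. Otherwise we use the classical Poincar\'e--Perron argument.

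Let $v_n^\pm$ be the coordinates of $v_n$ in the eigenbasis, $q_n=|v_n^-|/|v_n^+|\in[0,\infty]$, and $\vartheta=(\lambda_-/\lambda_+)^{1/2}<1$. For each $\delta\in(0,1)$ there is $n_\delta$ such that
\[
n\ge n_\delta,\quad q_n\le1/\delta\quad\Longrightarrow\quad q_{n+1}\le\max\{\delta,\vartheta q_n\}.
\]
Hence either $q_n\to0$ and $|v_n|^{1/n}\to\lambda_+$, or $q_n\to\infty$ and $|v_n|^{1/n}\to\lambda_-$.

Put $n_0=n_{1/2}$. The first case occurs when $q_{n_0}=0$. To obtain the second, choose for each $N>n_0$ a unit vector $v_{n_0}$ with $q_N=\infty$. Then $q_n>2$ for $n_0\le n\le N$. A limit point of these vectors has $q_n\ge2$ for all $n\ge n_0$, so it belongs to the second case. The elements of the second kind, together with $0$, form a proper nonzero subspace, which is the line $\mathcal L$.

(3) By (Q3), $|\psi(w)|=|w|^{d\beta+o(1)}$ as $w\to\infty$, with $\beta=\beta_d^-$ or $\beta_d^+$ respectively. Then (\ref{rep}) gives $|D^2u(x)|=|x|^{1/\beta+o(1)}$. The upper bound for $\sup_{B_R}|u|$ follows by integration. The lower bound follows from Lemma \ref{le2.1} and scaling.
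\end{proof}

\section{Subcubic solutions of Bellman equations: Classification Theorem}

For a convex operator $F$ we define
\[
\sigma(F):=1/\beta_1^+ .
\]
By Definition \ref{def4.1}, $\sigma(F)<1$ if and only if some nonzero solution of $X'=KX$ turns by less than $2\pi$ on $[0,2\pi]$. Here $K$ is built from $F_\infty$ by (\ref{curve}).

\begin{theorem}\label{th5.1}
Assume $(\mathbf{H2.1})$ and $(\mathbf{H2.2})$, and let $\sigma=\sigma(F)$.

{\rm(i)} If $\sigma\ge1$, every subcubic entire solution is a polynomial of degree at most two.

{\rm(ii)} If $\sigma<1$, there is a line $\mathcal L$ in the two-dimensional space $\V_F$ such that the non-quadratic subcubic entire solutions are exactly those given by
\[
D^2u(z_0+\psi(w))=\M(w,h(w)),\qquad z_0\in\C,\quad\psi\in\V_F\setminus\mathcal L .
\]
Modulo affine functions, they are in bijection with the pairs $(z_0,\psi)$. All of them satisfy $\sup_{B_R}|u|=R^{2+\sigma+o(1)}$.

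{\rm(iii)} Assume in addition $(\mathbf{H2.3})$. A nonzero solution that is homogeneous of some degree in $(2,3)$ exists if and only if $\sigma<1$, and its degree is then $2+\sigma$. If $U$ is one such solution, the others are the positive multiples of $U(x)$ and of $U(-x)$. Let $X_\pm$ be the $1$-loops for $\beta_\pm:=\beta_1^\pm$. Up to affine functions, the solutions in {\rm(ii)} are given by
\begin{equation}\label{explicit}
\begin{aligned}
x&=x_0+c_-e^{\beta_-t}X_-(s)+c_+e^{\beta_+t}X_+(s),\qquad x_0\in\R^2,\ c_-\in\R,\ c_+\ne0,\\
u&=\sum_{i,j\in\{-,+\}}\frac{c_ic_j\,\beta_i\beta_j\,e^{(1+\beta_i+\beta_j)t}}{(1+\beta_i)(1+\beta_i+\beta_j)}\,\langle M(s)X_i(s),X_j(s)\rangle .
\end{aligned}
\end{equation}
\end{theorem}

The theorem will follow from Section 4 and the next inequality.

\begin{proposition}\label{pro5.1}
Under $(\mathbf{H2.1})$, $(\mathbf{H2.2})$ and $(\mathbf{H2.3})$, we have $\beta_1^-\le1$, and $\beta_d^+\le1$ for all $d\ge2$.
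\end{proposition}

Concavity of $h$ means that $g''+g\le0$ in the sense of distributions, and $|Dh|^2=g^2+g'^2$. We first work in the convex class
\[
\mathcal G:=\{g\in C^\infty(\R/2\pi\Z):\ g''+g<0,\ \ g^2+g'^2<1\}.
\]
Let $g\in\mathcal G$, and let $X=re_\theta$ be a nonzero solution of (\ref{ode}) with $\beta=1$. Since $\theta'>0$, we can use $\theta$ as the variable. A dot denotes $d/d\theta$. We put
\[
e:=e_\theta,\qquad n:=Je_\theta,\qquad H:=M/r .
\]
We also introduce the linear functionals $\ell_s(\M(\zeta,\tau)):=\tau-Dh(e^{is})\cdot\zeta$. They satisfy
\begin{equation}\label{ell}
\ell_s(M(s))=\ell_s(M'(s))=0,\qquad\ell_s(M''(s))<0,\qquad\ell_s(v\otimes v)>0\ \ \mbox{for }v\ne0 .
\end{equation}
Indeed, $\ell_s(M''(s))$ is a positive multiple of $g''(s)+g(s)$. The last inequality holds because $|Dh|<1$ and $\tau=|\zeta|$ for the matrix $v\otimes v$.

\begin{lemma}\label{le5.1}
We have $\dot He=Hn$ and $\ddot H+H=-m\,n\otimes n$, where $m$ is a smooth positive function.
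\end{lemma}

\begin{proof}
Equation (\ref{ode}) reads $M(\dot re+rn)=r\dot Me$. Substituting $M=rH$ gives $\dot He=Hn$. Differentiating this identity, with $\dot e=n$ and $\dot n=-e$, gives $(\ddot H+H)e=0$. By symmetry, $\ddot H+H=-m\,n\otimes n$ for a scalar $m$. By (\ref{ell}),
\[
-m\,\ell_s(n\otimes n)=\ell_s(\ddot H+H)=\dot s^2\,\ell_s(M''(s))/r<0,
\]
so $m>0$.
\end{proof}

\begin{lemma}\label{le5.2}
For $g\in\mathcal G$ we have $\Theta_1(1,\theta_0)>\pi$ for every $\theta_0$.
\end{lemma}

\begin{proof}
Let $\theta_0<\theta_1$ correspond to $s=0$ and $s=2\pi$, and put $G:=\ell_0(H)$. By (\ref{ell}), $G$ and $\dot G$ vanish at $\theta_0$ and $\theta_1$. Integration by parts gives
\[
\int_{\theta_0}^{\theta_1}(\ddot G+G)\sin(\theta-\theta_0)\,d\theta=0 .
\]
By Lemma \ref{le5.1}, $\ddot G+G=-m\,\ell_0(n\otimes n)<0$. So the sine changes sign, and $\theta_1-\theta_0>\pi$.
\end{proof}

\begin{lemma}\label{le5.3}
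For $g\in\mathcal G$ we have $\beta_1^-\ne1$.
\end{lemma}

\begin{proof}
Suppose that $\beta_1^-=1$, and let $X$ be a $1$-loop. Then $H$ and $m$ are $2\pi$-periodic in $\theta$. We will find another solution that turns by more than $2\pi$, in contradiction with Definition \ref{def4.1}.

(1) By Lemma \ref{le5.1}, the matrices of $H$ and $\dot H$ in the frame $(e,n)$ have the form
\[
H=\begin{pmatrix}a_0&a_1\\a_1&a_2\end{pmatrix},\qquad\dot H=\begin{pmatrix}a_1&a_2\\a_2&a_3\end{pmatrix},
\]
and
\[
\dot a_0=3a_1,\qquad\dot a_1=2a_2-a_0,\qquad\dot a_2=a_3-2a_1,\qquad\dot a_3=-3a_2-m .
\]
Eliminating $a_1,a_2,a_3$, we obtain
\begin{equation}\label{four}
\mathcal Da_0=-6m,\qquad\mathcal D:=(\partial_\theta^2+1)(\partial_\theta^2+9).
\end{equation}

(2) Let $Y$ be the solution of (\ref{ode}) with $Y=n/r$ at $s=0$. Since $\det(X,Y)\equiv1$, we have $Y=bX+n/r$, with $b=0$ at $s=0$. Taking the $e$-component of $Y'=KY$ and using $\theta'=\langle Ke,n\rangle$, we get
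\[
b'=r^{-2}\big(\langle Kn,e\rangle+\langle Ke,n\rangle\big).
\]
Now $K=(r'/r)I+\theta'H^{-1}\dot H$. Also $H^{-1}=-r^2\adj H$, because $\det H=-r^{-2}$. The off-diagonal entries of $(\adj H)\dot H$ are $a_2^2-a_1a_3$ and $a_0a_2-a_1^2$. Therefore
\[
\dot b=\det\dot H-\det H .
\]
The quadratic form $\det$ has the polarization $B(P,Q)=\frac12\tr((\adj P)Q)$, and $B(n\otimes n,H)=a_0/2$. Integrating by parts over one period, we find that the increment of $b$ is
\begin{equation}\label{incr}
\Delta b=-\int_0^{2\pi}B(\ddot H+H,H)\,d\theta=\frac12\int_0^{2\pi}m\,a_0\,d\theta .
\end{equation}

(3) Let $\Gamma$ be the $2\pi$-periodic function with
\[
\Gamma(\phi)=(\pi-\phi)\sin^3\phi,\qquad0\le\phi\le2\pi .
\]
It is positive off $\pi\Z$ and of class $C^2$. Its third derivative jumps by $12\pi$ at $0$. Since $\mathcal D\sin^3\phi=0$, we have $\mathcal D\Gamma=12\pi\delta_0+p$ on the circle, where $p$ is a trigonometric polynomial with frequencies $1$ and $3$ only.

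By (\ref{four}), $\Gamma*m=-2\pi a_0-\frac16\,p*a_0$. Again by (\ref{four}), $m$ is orthogonal to the frequencies $1$ and $3$. Together with (\ref{incr}), this gives
\begin{equation}\label{key}
\Delta b=-\frac1{4\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\Gamma(\theta-\tilde\theta)\,m(\theta)\,m(\tilde\theta)\,d\theta\,d\tilde\theta<0 .
\end{equation}

(4) The angle from $X$ to $Y=bX+n/r$ stays in $(0,\pi)$. It equals $\pi/2$ at $s=0$, and by (\ref{key}) it exceeds $\pi/2$ at $s=2\pi$. Since $X$ turns by exactly $2\pi$, the solution $Y$ turns by more than $2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro5.1}]
Let first $g\in\mathcal G$. Applying Lemma \ref{le5.2} on $d$ consecutive periods gives $\Theta_d(1,\cdot)>d\pi$. Hence $\beta_d^+<1$ for $d\ge2$.

Next we compute $\beta_1^\pm$ for $g\equiv-c$, $0<c<1$, which is the case of Pucci's operator. Let $Q_s$ be the rotation by $s/2$, and let $q^2=(1-c)/(1+c)$, $q>0$. Then $M(s)=Q_s^T\,\mathrm{diag}(q,-1/q)\,Q_s$, and $Z=Q_sX$ solves
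\[
Z'=\frac12\begin{pmatrix}0&-1-\beta(1+q^{-2})\\1+\beta(1+q^2)&0\end{pmatrix}Z .
\]
The frequency $\omega$ of this system satisfies $\omega^2=\frac14+\beta(\beta+1)/(1-c^2)$. The vector $X$ turns by $2\pi$ on $[0,2\pi]$ exactly when $Z$ turns by $3\pi$, that is, when $\omega=3/2$. Thus
\begin{equation}\label{pucci}
\beta_1^\pm(\beta_1^\pm+1)=2(1-c^2),
\end{equation}
and $\beta_1^-<1$.

By Remark \ref{re4.1}, $\beta_1^-$ is continuous along segments in the convex set $\mathcal G$. By Lemma \ref{le5.3}, it never equals $1$ there. So $\beta_1^-<1$ on all of $\mathcal G$.

For a general $g$, let $\varrho_\varepsilon\ge0$ be a mollifier on the circle. For small $\varepsilon$, the function $g_\varepsilon=g*\varrho_\varepsilon-\varepsilon$ belongs to $\mathcal G$, and $g_\varepsilon^2+g_\varepsilon'^2\le(k+\varepsilon)^2$. Moreover $g_\varepsilon\to g$ in $W^{1,1}$. Remark \ref{re4.1} gives the result.
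\end{proof}

\begin{proof}[Proof of Theorem \ref{th5.1}]
Let $u$ be a non-quadratic entire solution of polynomial growth, and let $d$ be the degree of its Hessian. By Theorems \ref{th3.1} and \ref{th4.2}, its growth exponent is $2+1/\beta$ for some $\beta\in\{\beta_d^-,\beta_d^+\}$. So $u$ is subcubic if and only if $\beta>1$. By Proposition \ref{pro5.1}, applied to $F_\infty$, this holds if and only if $d=1$, $\beta_1^+>1$ and $\psi\notin\mathcal L$. With Remark \ref{re3.1}, this proves (i) and (ii).

Assume now $(\mathbf{H2.3})$. The existence statement and the degree in (iii) follow in the same way from Theorem \ref{th4.1}. If $\sigma<1$, then $\beta_-\le1<\beta_+$. By Lemma \ref{le4.1}, the loop $X_+$ is therefore unique up to a real factor $c$. Replacing $X_+$ by $cX_+$ replaces $U(x)$ by $c^2U(x/c)$, which proves the uniqueness.

The space $\V_F$ is spanned by $\psi_\pm$, and $\mathcal L=\R\psi_-$. This gives the first line of (\ref{explicit}). Normalize $u(x_0)=0$ and $Du(x_0)=0$. Integrating $\partial_t[Du(x)]=e^tM\partial_tx$ from $t=-\infty$ gives
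\[
Du(x)=\sum_i\frac{c_i\beta_i}{1+\beta_i}\,e^{(1+\beta_i)t}MX_i .
\]
Integrating $\partial_t[u(x)]=\langle Du(x),\partial_tx\rangle$ gives the second line.
\end{proof}

\begin{remark}
Subcubic solutions need not be homogeneous, even after a translation. If $c_-\ne0$ in (\ref{explicit}), the Hessian grows like $|x|^\sigma$ at infinity. At $x_0$ it vanishes to the order $1/\beta_-\ge1$.
\end{remark}

\section{Finite families of operators and optimal regularity}

We now consider the Bellman operators
\begin{equation}\label{fin}
F(M)=\max_{1\le j\le N}\tr(A_jM),\qquad A_j\in\mathcal S,\quad A_j>0 .
\end{equation}
Multiplying $A_j$ by a positive number does not change the solutions, so we take $\det A_j=1$. The cone $\{F=0\}$ consists of finitely many planar faces. We discard the matrices that do not define a face, and number the others in the order in which $M(s)$ visits their faces. We shift the origin of $s$ to the beginning of the first face. By Lemma \ref{le4.1}, this does not affect $\beta_d^\pm$.

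On the $j$-th face, $A_j^{1/2}MA_j^{1/2}$ is trace free and has determinant $-1$. It therefore equals $\M(e^{i\phi(s)}/2,0)$ for a Lipschitz function $\phi$. Hence
\[
K=\phi'A_j^{1/2}JA_j^{-1/2}=\phi'E_j,\qquad E_j:=A_jJ,\qquad E_j^2=-I,
\]
and $\phi'>0$ because $W>0$. Let $\alpha_j$ be the increment of $\phi$ on this face. It is the opening angle of the face for the quadratic form $-\det$. The transfer matrix of (\ref{ode}) over one period is then
\begin{equation}\label{mono}
T(\beta)=e^{\beta\alpha_NE_N}\cdots e^{\beta\alpha_1E_1},\qquad e^{\alpha E_j}=\cos\alpha\,I+\sin\alpha\,E_j .
\end{equation}

\begin{remark}\label{re6.1}
For one operator we have $\alpha_1=2\pi$. For two non-proportional operators we have $\alpha_1=\alpha_2=\pi$. In both cases $\Theta_1(1,\cdot)\equiv2\pi$, so $\sigma(F)=1$, in agreement with \cite{CDS}. Three linearly dependent positive matrices also lead to one of these cases, since one of them is then a nonnegative combination of the other two.
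\end{remark}

\begin{theorem}\label{th6.1}
Let $F$ be given by (\ref{fin}), with three linearly independent matrices $A_1,A_2,A_3$. Then $\sigma(F)<1$, and $1/\sigma(F)$ is the smallest root $\beta>1$ of the equation $\tr T(\beta)=2$. In particular, (\ref{eq}) has a homogeneous solution that is not $C^{2,1}$ at the origin.
\end{theorem}

\begin{proof}
The cone $\{F\le0\}$ is simplicial, so $0<\alpha_j<\pi$. Put $P_j=e^{\alpha_jE_j}$. Formula (\ref{mono}) is valid for all real $\beta$. The periodic matrix $M(s)^{-1}$ solves (\ref{ode}) with $\beta=-1$, so $T(-1)=I$, that is, $P_1P_2P_3=I$. Hence
\[
T(1)=P_3P_2P_1=P_2^{-1}P_1^{-1}P_2P_1
\]
is a commutator, and
\[
\tr T(1)=2-\det(P_1P_2-P_2P_1)=2-\sin^2\alpha_1\,\sin^2\alpha_2\,\det(E_1E_2-E_2E_1).
\]
Let $A=A_1^{-1/2}A_2A_1^{-1/2}$. Then $\det A=1$ and $A\ne I$. The matrix $E_1E_2-E_2E_1$ is conjugate to $JAJ+A=A-\adj A$, which is symmetric, trace free and nonzero. Its determinant is thus negative, and $\tr T(1)>2$.

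It follows that $T(1)$ has an eigenvector $e_{\theta_0}$ with a positive eigenvalue different from $1$. So $\Theta_1(1,\theta_0)\in2\pi\Z$. On each of the three faces, a solution with $\beta=1$ turns by an angle in $(0,\pi)$. Therefore $\Theta_1(1,\theta_0)=2\pi$. By (\ref{der}), $\Theta_1(1,\cdot)-2\pi$ changes sign at $\theta_0$, and hence $\beta_1^-<1<\beta_1^+$.

For $\beta\in(\beta_1^-,\beta_1^+)$, the function $\Theta_1(\beta,\cdot)$ takes the value $2\pi$, but there is no $1$-loop. So $T(\beta)$ has a positive eigenvalue different from $1$, and $\tr T(\beta)>2$. At $\beta_1^+$ the trace equals $2$. The last claim follows from Theorem \ref{th5.1}.
\end{proof}

In the opposite direction, most rotational symmetries exclude non-quadratic subcubic solutions.

\begin{proposition}\label{pro6.1}
Assume $(\mathbf{H2.1})$ and $(\mathbf{H2.2})$. Let $Q$ be the rotation by $\pi/N$, where $N\ge2$ and $N\ne3$. If $F_\infty(Q^TMQ)=F_\infty(M)$ for all $M$, then $\sigma(F)\ge1$.
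\end{proposition}

\begin{proof}
We have $M(s+2\pi/N)=Q^TM(s)Q$. So if $X$ is a $1$-loop, then $QX(s+2\pi/N)$ is a $1$-loop for the same $\beta$. Suppose that $\beta_1^-<\beta_1^+$. By Lemma \ref{le4.1}, $QX(s+2\pi/N)=cX(s)$ with $c$ real. Iterating $N$ times gives $c^N=-1$, so $c=-1$. Therefore
\[
\theta(s+2\pi/N)-\theta(s)+\pi/N\in\pi+2\pi\Z .
\]
The increment $\theta(s+2\pi/N)-\theta(s)$ is then constant, and so equals $2\pi/N$. Thus $3/N$ is an odd integer, which is excluded. We conclude that $\beta_1^+=\beta_1^-$, and Proposition \ref{pro5.1} gives $\beta_1^+\le1$.
\end{proof}

The case $N=2$ covers every uniformly elliptic operator of the form $\tr M+\|M-\frac12(\tr M)I\|$, where $\|\cdot\|$ is an arbitrary seminorm.

Finally, we turn the classification into a regularity theorem. The proof is a standard blow-up argument in the style of Simon \cite{Si} and Serra \cite{Se}.

\begin{theorem}\label{th6.2}
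Assume $(\mathbf{H2.1})$, $(\mathbf{H2.2})$ and $(\mathbf{H2.3})$. For every $0<\alpha<\min\{\sigma(F),1\}$ there is $C$ such that all solutions of $F(D^2u)=0$ in $B_1$ satisfy
\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)} .
\]
If $\sigma(F)<1$, there is a solution that is not in $C^{2,\alpha}(B_{1/2})$ for any $\alpha>\sigma(F)$.
\end{theorem}

\begin{proof}
The last claim follows from Theorem \ref{th5.1}(iii). For the first, let $S(r)$ be the supremum of $\rho^{-\alpha}\,\mathrm{osc}_{B_\rho(x)}D^2u$ over $r\le\rho\le1/4$, $x\in B_{1/2}$ and all solutions with $\|u\|_{L^\infty(B_1)}\le1$. It is finite by Lemma \ref{le2.1}. Suppose that it is unbounded as $r\to0$. Then there are $u_n$, $x_n$ and $r_n\to0$ with
\[
\omega_n:=\mathrm{osc}_{B_{r_n}(x_n)}D^2u_n\ge\tfrac12\,r_n^\alpha S(r_n)>0 .
\]
Let $p_n$ be the second order Taylor polynomial of $u_n$ at $x_n$, and put
\[
v_n(y):=\frac{(u_n-p_n)(x_n+r_ny)}{r_n^2\,\omega_n},\qquad N_n:=\frac{D^2u_n(x_n)}{\omega_n}.
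\]
Then $F(N_n)=0$, $F(N_n+D^2v_n)=0$ and $\mathrm{osc}_{B_1}D^2v_n=1$. Moreover, $|D^2v_n|\le2R^\alpha$ on $B_R$ for $1\le R\le1/(4r_n)$.

Along a subsequence, $F(N_n+\cdot)$ converges locally uniformly to a convex operator $\tilde F$ satisfying $(\mathbf{H2.1})$. By Lemma \ref{le2.1}, we may also assume that $v_n\to v$ in $C^2_{loc}$. The function $v$ is a non-quadratic entire solution for $\tilde F$, and $|v(y)|\le C(1+|y|)^{2+\alpha}$. Theorem \ref{th5.1} then gives $\sigma(\tilde F)\le\alpha$.

If $N_n$ has a bounded subsequence, then $\tilde F_\infty=F$, which contradicts $\alpha<\sigma(F)$. Otherwise we may assume that $|N_n|\to\infty$ and $N_n/|N_n|\to N$. For $t\in\R$ and $\lambda_n=1+t/|N_n|$, homogeneity gives
\[
F(N_n+M+tN_n/|N_n|)=\lambda_nF(N_n+M/\lambda_n).
\]
In the limit, $\tilde F(M+tN)=\tilde F(M)$. So $\tilde F_\infty$ is a maximum of forms $\tr(AM)$ with $A>0$ and $\tr(AN)=0$. These matrices $A$ lie in a plane, so the cone they generate has at most two extreme rays. By Remark \ref{re6.1}, $\sigma(\tilde F)=1$, which contradicts $\alpha<1$.

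Hence $S$ is bounded, and the estimate follows.
\end{proof}

\begin{remark}
Theorem \ref{th6.2} makes no claim at the endpoint $\alpha=\min\{\sigma(F),1\}$. For two operators the endpoint estimate is proved in \cite{CDS}.
\end{remark}

\section{Appendix: Proof of Lemma \ref{le2.2}}

\begin{proof}
(1) Suppose first that $\mu$ and $\nu$ have compact support. Let $\mathbf S$ and $\mathbf C$ be the Beurling and Cauchy transforms. Since $\mathbf S$ is an isometry of $L^2$, for each $a\in\C$ the equation
\[
\omega=\mu(a+\mathbf S\omega)+\nu\,\overline{(a+\mathbf S\omega)}
\]
has a unique solution $\omega\in L^2$. It has compact support and depends real-linearly on $a$. The map $aw+\mathbf C\omega$ solves the differential equation in (\ref{belt}), so it has a quasiregular representative. It equals $aw+O(1/w)$ at infinity, and by (Q1) it is a homeomorphism when $a\ne0$. Subtracting the values at $0$, we get a two-dimensional space of solutions of (\ref{belt}) whose nonzero elements are homeomorphisms. Evaluation at $1$ is an isomorphism of this space onto $\C$.

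(2) In general, we apply (1) to $\mu\mathbf 1_{B_R}$ and $\nu\mathbf 1_{B_R}$, and choose the basis with values $1$ and $i$ at the point $1$. We let $R\to\infty$ and apply (Q4) to this basis and to its real linear combinations. This gives a two-dimensional space $\V_0\subset\V$. For $w_0\ne0$, evaluation at $w_0$ is injective on $\V_0$, and hence an isomorphism onto $\C$.

(3) It remains to show that $\V=\V_0$. Let $\psi\in\V\setminus\{0\}$, and take $\chi\in\V_0$ with $\chi(1)=\psi(1)$. The maps $\psi_t=\psi-t\chi$ are $\kappa$-quasiregular, and $\psi_t(1)\ne0$ for $t<1$. Let $\mathcal I$ be the set of $t\in[0,1)$ for which $\psi_t$ is a homeomorphism. It contains $0$, and it is closed in $[0,1)$ by (Q4).

To see that $\mathcal I$ is open, let $t\in\mathcal I$. Choose $R_n\to\infty$ with $|\psi_t(R_n)|/|\chi(R_n)|\to c\in[0,\infty]$. Let $t'\ne t$ be close to $t$, and write $\psi_{t'}=\psi_t-(t'-t)\chi$. By (Q3), on the circles $|w|=R_n$ with $n$ large, one of these two terms is at least twice the other in modulus. It is the first term if $c>0$, and the second if $c=0$. The larger term is a homeomorphism and tends to infinity. So for each $b\in\C$, the map $\psi_{t'}-b$ has winding number one on these circles when $n$ is large. By (Q1) and the argument principle, $\psi_{t'}$ takes every value exactly once. Thus $t'\in\mathcal I$.

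Therefore $\mathcal I=[0,1)$. By (Q4), $\psi_1$ is a homeomorphism or zero. Since $\psi_1(0)=\psi_1(1)=0$, it is zero, and $\psi=\chi\in\V_0$.
\end{proof}

\end{document}
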